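\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}

\title[Higher regularity for concave, non-local equations]{Higher regularity for concave, non-local parabolic equations with critical drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The non-local Evans--Krylov theorem gives a $C^{\s+\alpha}$ estimate for concave equations of order $\s$, with a small $\alpha$ that depends on the ellipticity constants. We show that solutions of the extremal (Pucci) equations are much more regular, whatever these constants are. For every $\s>1$ they have H\"older continuous second derivatives. For $\s=1$, where the drift is critical, we find the sharp exponent explicitly. For $\s<1$ we reach every exponent below $1+\s$. The estimates require no regularity in time of the boundary data. For stationary Bellman equations built from an arbitrary uniformly elliptic family of symmetric stable operators, we prove that the Evans--Krylov exponent does not depend on the ellipticity constants.
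\end{abstract}

\maketitle

\section{Introduction}

This work concerns the regularity, beyond the Evans--Krylov theorem, of solutions to
\begin{align}\label{eq}
u_t-\cM^-_\cL u=f \text{ in } B_1\times(-1,0],\qquad \cM^-_\cL u:=\inf_{L\in\cL}Lu.
\end{align}
The operators have order $\s\in(0,2)$ and are given by
\begin{align*}
L_{K,b}u(x)&:=\int\delta u(x;y)K(y)\,d\nu(y)+b\cdot Du(x),\qquad d\nu(y):=\frac{(2-\s)\,dy}{|y|^{n+\s}},\\
\delta u(x;y)&:=u(x+y)-u(x)-Du(x)\cdot y\chi_{B_1}(y).
\end{align*}
They are taken from the class $\cL_0$, defined by $0<\lambda\le K\le\Lambda$ and, for $\s\geq1$, by
\begin{align}\label{drift}
\sup_{r\in(0,1]}\Big|b-\int_{B_1\setminus B_r}yK(y)\,d\nu(y)\Big|\le\beta.
\end{align}
This is the class with critical drift of H. Chang Lara and G. D\'avila \cite{CD2,CD3}.\footnote{In \cite{CD3} the integral carries the opposite sign. We use the sign which makes the class invariant under rescaling. Each version is contained in the other after replacing $\beta$ by $3\beta$.} For $\s<1$ we require instead that $K$ is even and $b=0$, and we set $\beta=0$. Equation \eqref{eq} describes the value function of a controller who chooses the drift and the intensity of the jumps of a L\'evy process.

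For second order equations, the theorem of L. Evans \cite{E} and N. Krylov \cite{K} gives a $C^{2,\alpha}$ estimate. The optimal exponent is unknown in general. It can be smaller than one, see L. Caffarelli and U. Stefanelli \cite{CSt} for parabolic equations and X. Fern\'andez-Real \cite{F} for elliptic ones.

The non-local counterpart is the $C^{\s+\alpha}$ estimate of L. Caffarelli and L. Silvestre \cite{CS2}. Chang Lara and D\'avila \cite{CD3} proved it for parabolic equations with critical drift, with smooth kernels and boundary data Lipschitz in time. Schauder estimates are due to T. Jin and J. Xiong \cite{JX} and, for rough kernels, to J. Serra \cite{Se}. Parabolic versions with data H\"older or Dini continuous in time were obtained in \cite{CK,DZ,DJZ}. In all of these works the gain over $\max(1,\s)$ is small, and the value provided by the proof degenerates as $\Lambda/\lambda\to\infty$.

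X. Ros-Oton, C. Torres-Latorre and M. Weidner \cite{RTW} proved a one-sided bound on the Hessian for smooth kernels, extending the work of X. Cabr\'e, S. Dipierro and E. Valdinoci \cite{CDV}. They point out that any higher regularity has remained open since \cite{CS2}, and they ask whether solutions are $C^{1,1}$, at least when $\s\geq1$.

We address this question for the basic example of a concave non-local operator, the extremal one. We only use that the controller may change the small jumps without changing the rest of the strategy.

\begin{definition}\label{free}
A family $\cL\subset\cL_0$ has \emph{free small jumps} if, for every $L_{K,b}\in\cL$, every $r\in(0,1]$ and every even $K'$ with values in $[\lambda,\Lambda]$, the operator with kernel $K'\chi_{B_r}+K\chi_{B_r^c}$ and the same $b$ belongs to $\cL$.
\end{definition}

One example is $\cL_0$ itself. Another is the family of all even kernels with $b=0$, which gives the Pucci operator of \cite{CS1}. One may also restrict $b$, or the jumps longer than one, in any way. Changing $u$ to $-u$ covers the maximal operators.

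Let $a_n:=\pi^{(n+1)/2}/\Gamma(\frac{n+1}2)$, so that $L_{\Lambda,0}=-a_n\Lambda(-\Delta)^{1/2}$ when $\s=1$. The data are measured by
\begin{align*}
\cN:=\sup_{t\in(-1,0]}\big(\|u(t)\|_{L^\infty(\R^n)}+[u(t)]_{C^\alpha(B_1^c)}+\|f(t)\|_{C^\alpha(B_1)}\big).
\end{align*}
Our main result is the following.

\begin{theorem}\label{main}
Let $\cL\subset\cL_0$ have free small jumps, and let
\begin{align*}
\gamma_*:=\begin{cases}
1+\s&\text{if }\s<1,\\[2pt]
2-\dfrac2\pi\arctan\dfrac{\beta}{a_n\Lambda}&\text{if }\s=1,\\[6pt]
2+\kappa&\text{if }\s>1,
\end{cases}
\end{align*}
where $\kappa\in(0,\s-1)$ is a constant depending only on $n,\s,\lambda,\Lambda,\beta$. Let $f$ be continuous and let $u$ be a bounded viscosity solution of \eqref{eq}. If $\alpha>0$ and $\s+\alpha<\gamma_*$ is not an integer, then
\begin{align}\label{est}
\sup_{t\in(-1/2,0]}\big(\|u(t)\|_{C^{\s+\alpha}(B_{1/2})}+\|u_t(t)\|_{L^\infty(B_{1/2})}\big)\le C\cN,
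\end{align}
with $C$ depending only on $n,\s,\lambda,\Lambda,\beta$ and $\alpha$. Moreover:
\begin{enumerate}
\item For $\s=1$ and $\beta>0$ the exponent is sharp. For $\cL=\cL_0$ there is a stationary solution, with Lipschitz $f$ and Lipschitz boundary data, which is not in $C^\gamma(B_{1/2})$ for any $\gamma>\gamma_*$.
\item For $\s>1$ and any $\alpha\in(2-\s,1)$ such that $\cN<\infty$, the solution is $C^{\s+\alpha}$ in space around every point of $B_{1/2}\times(-1/2,0]$ where $D^2u\neq0$.
\end{enumerate}
\end{theorem}

For the extremal equations of order $\s>1$ the answer to the question in \cite{RTW} is therefore positive, and the Hessian is even H\"older continuous. For $\s\le1$ the exponent does not depend on $\lambda$.

No modulus of continuity in time enters $\cN$. Thus, for these equations, the hypothesis on the boundary data made in \cite{CD3} and weakened in \cite{CK} is needed neither for the spatial estimate nor for the bound on $u_t$. Some regularity of the data in space is necessary because the kernels are rough, see \cite[Section 5]{Se}.

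The same method applies to Bellman equations with arbitrary families of stable operators. As in \cite{RS}, let $\cL_*\subset\cL_0$ consist of the operators with $b=0$ and $K$ even and homogeneous of degree zero.

\begin{theorem}\label{stable}
There is $\kappa_*>0$, depending only on $n$ and $\s$, with the following property. Let $0<\lambda\le\Lambda$ and $\cL\subset\cL_*$ be arbitrary, and let $u$ be a bounded viscosity solution of \eqref{eq}, with $u$ and $f$ independent of time. Then \eqref{est} holds whenever $\alpha>0$ and $\s+\alpha<\max(1,\s)+\kappa_*$ is not an integer.
\end{theorem}

We do not determine the best $\kappa$ or $\kappa_*$, and we do not claim $C^{1,1}$ regularity for arbitrary families. Unlike those in \cite{CS2,CD3}, our constants depend on $\s$.

Both theorems start from the fact that a blow-up of order less than two of a concave equation is a concave function of $x$. For a concave function the best kernel is $K\equiv\Lambda$ at every point. If the small jumps are free, the diffusion in the limit equation is then linear. It also becomes linear around a large Hessian, and combining the two regimes takes us past the second order. For stable kernels we use instead that concave functions can be normalized by linear maps.

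The blow-up scheme is that of Serra \cite{Se}. The use of convex blow-ups comes from obstacle problems, and in \cite{RTW} their convexity is derived directly from the equation, by the Bernstein technique. An exponent involving the arctangent of a critical drift also appears in the obstacle problem studied in \cite{FR}.

The rest of the paper is organized in this way. Section \ref{prelim} collects the facts about viscosity solutions that we need. In Section \ref{increments} we derive equations for the increments of $u$ and reduce both theorems to a decay estimate. Section \ref{blow} studies the blow-up limits. Theorem \ref{main} is proved in Section \ref{below} for exponents below two and in Section \ref{further} for exponents above two. Section \ref{secstable} contains the proof of Theorem \ref{stable}.

\section{Preliminaries and Viscosity Solutions}\label{prelim}

We write $Q_r(x,t):=B_r(x)\times(t-r^\s,t]$, $Q_r:=Q_r(0,0)$ and $\omega(y):=\min(1,|y|^{-n-\s})$. We set $\cM^+_\cL:=\sup_{L\in\cL}L$ and $\cM^\pm:=\cM^\pm_{\cL_0}$. The increments in space are
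\begin{align*}
\Delta_hu:=u(\cdot+h)-u,\qquad \Delta^2_hu:=u(\cdot+h)+u(\cdot-h)-2u.
\end{align*}
For $z=(x,t)$ with $t\le0$, let $\langle z\rangle:=(|x|^2+(1-t)^{2/\s})^{1/2}$.

The rescaled function $u^r(x,t):=u(rx,r^\s t)$, with $r\le1$, satisfies
\begin{align*}
r^\s(L_{K,b}u)^r=L_{K(r\cdot),b_r}u^r,\qquad b_r:=r^{\s-1}\Big(b-\int_{B_1\setminus B_r}yK\,d\nu\Big).
\end{align*}
This operation preserves $\cL_0$, $\cL_*$ and Definition \ref{free}. If $\s>1$, $L\in\cL_0$ and $\ell$ is affine, then $|L\ell|\le C|D\ell|$. Consequently,
\begin{align}\label{affine}
|L_{K(r\cdot),b_r}\ell|\le Cr^{\s-1}|D\ell|.
\end{align}

\subsection{Viscosity solutions}
Let $I$ be an infimum or a supremum of operators $u\mapsto Lu+f_L$, where $L\in\cL_0$ and the functions $f_L$ are uniformly bounded and equicontinuous on compact sets. As in \cite{CD3}, sub and super solutions are continuous in the domain of the equation, and $t\mapsto u(t)$ is continuous with values in $L^1(\omega)$.

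We say that $u_t\le Iu$ if the following holds. Whenever a function $\varphi$, of class $C^2$ in $x$ and $C^1$ in $t$, touches $u$ from above at $(x,t)$ in $\overline B_\rho(x)\times(t-\tau,t]$, we have $\varphi_t\le Iu^\varphi$ at $(x,t)$. Here $u^\varphi$ equals $\varphi$ in $B_\rho(x)$ and $u$ outside. Super solutions are defined symmetrically. These inequalities are stable under locally uniform convergence with uniformly integrable tails.

We use the following elementary form of the doubling of variables (compare \cite{BI}). It applies to super solutions after a change of sign.

\begin{lemma}\label{doubling}
Let $\partial_tu_i\le I_iu_i$ for $i=1,\dots,m$, and let $\Phi\in C^2$. Suppose that
\[
\sum_i u_i(x_i,t)-\Phi(x_1,\dots,x_m,t)
\]
has a local maximum, relative to $\{t\le\bar t\}$, at $(\bar x,\bar t)$. For small $\rho>0$, let $u_i^\Phi$ be obtained from $u_i(\cdot,\bar t)$ by replacing it in $B_\rho(\bar x_i)$ with $u_i(\bar x_i,\bar t)+\Phi-\Phi(\bar x,\bar t)$, seen as a function of $x_i$ alone. Then
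\[
\Phi_t(\bar x,\bar t)\le\sum_iI_iu_i^\Phi(\bar x_i,\bar t).
\]
\end{lemma}

\begin{proof}
Adding to $\Phi$ a small multiple of $|x-\bar x|^4+(t-\bar t)^2$, we may assume that the maximum is strict. Give each $u_i$ its own time $t_i\le\bar t$, evaluate $\Phi$ at $t_1$, and subtract $k\sum(t_i-t_1)^2$. The new maximum points converge to the old one as $k\to\infty$. At such a point each $u_i$ is touched from above. When the $m$ inequalities are added, the time derivatives of the penalization cancel. It remains to let $k\to\infty$.
\end{proof}

\subsection{Previous Results}
The only regularity result that we quote is the H\"older estimate. It is proved in \cite{CD2} for $\s\geq1$, see also \cite[Section 2]{CD3}, and in \cite{CD1,SS} for even kernels of any order. The form below follows from the one for bounded functions by truncation.

\begin{theorem}[H\"older regularity]\label{holder}
There are $\bar\alpha\in(0,1)$ and $C$, depending only on $n,\s,\lambda,\Lambda,\beta$, such that if
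\begin{align}\label{ext}
w_t-\cM^+w\le F\quad\text{and}\quad w_t-\cM^-w\geq-F
\end{align}
in $Q_1$, for a constant $F\geq0$, then
\[
\|w\|_{C^{\bar\alpha}(Q_{1/2})}\le C\Big(\|w\|_{L^\infty(Q_1)}+\sup_{t\in(-1,0]}\|w(t)\|_{L^1(\omega)}+F\Big).
\]
\end{theorem}

We also need a weak Harnack inequality with exponent one. We include the proof, which uses the barrier of Silvestre \cite{Si}.

\begin{lemma}[Weak Harnack inequality]\label{harnack}
Let $W\geq0$ be continuous in $\R^n\times[-1,0]$ and satisfy $W_t-\cM^-W\geq-F$ in $B_2\times(-1,0]$, with $F\geq0$. Then
\[
\int_{Q_1}W\le C(W(0,0)+F).
\]
\end{lemma}

\begin{proof}
Fix $\eta\in C_c^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ in $B_1$. The function $\cM^-\eta$ is continuous, and positive where $\eta=0$. Hence $\cM^-\eta+C_1\eta\geq c_1>0$ in $B_2$ for some constants $C_1,c_1$. Let $c_0:=\min(c_1/|B_1|,\lambda(2-\s)3^{-n-\s})$, and solve
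\[
m'(t)=c_0\int_{B_1}W(x,t)\,dx-C_1m(t),\qquad m(-1)=0.
\]
Given $F'>F$, we claim that $W>\varphi:=m(t)\eta(x)-F'(t+2)$. Otherwise there is a first contact point, where $\eta>0$ and $t>-1$. Testing in balls whose radii tend to zero, we get at that point
\[
m'\eta-F'+F\geq m\cM^-\eta+c_0\int_{B_1}(W-\varphi)\geq c_0\int_{B_1}W-C_1m\eta\geq m'\eta,
\]
a contradiction. Therefore $W(0,0)+2F\geq m(0)\geq c_0e^{-C_1}\int_{Q_1}W$.
\end{proof}

\section{Equations for the increments by concavity and translation invariance}\label{increments}

Truncating the solution produces right hand sides which depend on the operator. We therefore consider
\begin{align}\label{bell}
u_t=\inf_{L\in\cL}(Lu+f_L),\qquad \sup_{L,t}\,[f_L(t)]_{C^\alpha}\le F.
\end{align}

\begin{lemma}\label{incr}
Let $u$ solve \eqref{bell}. Wherever all the translates involved solve their equations,
\begin{gather*}
(\Delta_hu)_t-\cM^+_\cL\Delta_hu\le F|h|^\alpha,\qquad (\Delta_hu)_t-\cM^-_\cL\Delta_hu\geq-F|h|^\alpha,\\
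(\Delta^2_hu)_t-\cM^+_\cL\Delta^2_hu\le2F|h|^\alpha.
\end{gather*}
\end{lemma}

\begin{proof}
This is standard, and we recall the argument for the last inequality. Let $\Delta_h^2u-\varphi$ have a strict maximum. Apply Lemma \ref{doubling} to
\[
u(x_1+h,t)+u(x_2-h,t)-2u(x_3,t)-\varphi(x_3,t)-\frac{|x_1-x_3|^2+|x_2-x_3|^2}\e.
\]
Choose $L$ almost optimal at $x_3$ and use it at the other two points. The ball $B_\rho$ contributes at most $C_\e\rho^{2-\s}$. For the remaining small $y$, maximality bounds the sum of the increments by $\delta\varphi(x_3;y)$. Let $\rho\to0$ and then $\e\to0$. The first two inequalities are obtained in the same way with two points.
\end{proof}

The next lemma is a variant of the iteration on incremental quotients in \cite{CK}.

\begin{lemma}\label{iterate}
Let $\mu\in[0,1)$ and $0<\theta<\min(1,\s+\mu)$. Suppose that, for every $|h|\le1$, the function $w=\Delta_hv$ satisfies \eqref{ext} in $Q_1$ with $F=|h|^\mu$, and that
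\[
\|w\|_{L^\infty(Q_1)}\le1,\qquad\sup_{t\in(-1,0]}\|w(t)\|_{L^1(\omega)}\le|h|^\mu.
\]
Then $|\Delta_hv|\le C|h|^\theta$ in $Q_{1/2}$.
\end{lemma}

\begin{proof}
Assume that $|\Delta_hv|\le C|h|^s$ in some cylinder, with $0\le s\le\theta$. This holds in $Q_1$ for $s=0$. Around each point of a smaller cylinder, apply Theorem \ref{holder} at the scale $\rho=c|h|^{(s-\mu)^+/\s}$. We have $\rho>2|h|$ for small $h$, because $s-\mu<\s$. The rescaled tail and right hand side are bounded by $C(|h|^s+\rho^\s|h|^\mu)\le C|h|^s$. Hence
\[
|\Delta_{2h}v-2\Delta_hv|=|\Delta_h\Delta_hv|\le C|h|^{s'},\qquad s':=s+\bar\alpha\Big(1-\frac{(s-\mu)^+}\s\Big).
\]
Summing over the dyadic multiples of $h$ gives $|\Delta_hv|\le C|h|^{\min(s',\theta)}$. The gain $s'-s$ is bounded below, so we reach $\theta$ in finitely many steps.
\end{proof}

\begin{definition}
Given $\alpha,\theta\in(0,1)$, a \emph{normalized solution} is a continuous function on $\R^n\times(-\infty,0]$ with $\sup_t\|u(t)\|_{C^\theta(\R^n)}\le1$ which solves \eqref{bell} in $Q_1$ with $F=1$, where $f_L$ depends on $L=L_{K,b}$ only through $K\chi_{B_1^c}$.
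\end{definition}

For $N:=\lfloor\s+\alpha\rfloor$ we define
\[
[w]_r:=r^\theta\sup_{t\in(-r^\s,0]}[w(t)]_{C^\theta(B_r)},\qquad E_w(r):=\min_{\deg p\le N}[w-p]_r.
\]
The polynomials $p$ depend only on $x$. The seminorm $[w]_r$ does not see functions of $t$ alone, which is what allows us to dispense with regularity in time.

\begin{proposition}\label{reduction}
Let $\alpha\in(0,1)$ with $\s+\alpha\notin\mathbb N$, and let $\alpha<\theta<\min(1,\s+\alpha)$. Estimate \eqref{est} follows if all normalized solutions, for the rescalings of $\cL$, satisfy
\begin{align}\label{decay}
E_u(r)\le Cr^{\s+\alpha}\quad\text{for every }r>0.
\end{align}
In the stationary case it suffices to consider stationary normalized solutions.
\end{proposition}

\begin{proof}
Let $u$ solve \eqref{eq} with $\cN\le1$, and let $d(x):=\min(1,\dist(x,\partial B_1))$. We first show that
\begin{align}\label{weighted}
|\Delta_hu(x,t)|\le C(|h|/d(x))^\mu\quad\text{for all }x\in\R^n
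\end{align}
with $\mu=\alpha$ and $t\geq-3/4$. Outside $B_1$ this holds by hypothesis for every $\mu\in[0,\alpha]$, and it holds everywhere for $\mu=0$.

Suppose that \eqref{weighted} holds for some $\mu\le\alpha$. Rescale around $x_0\in B_1$ by the factor $\rho=cd(x_0)$. Since $\mu<1$, the average of $d^{-\mu}$ over any ball of radius at least $\rho$ is at most $C\rho^{-\mu}$. So the hypotheses of Lemma \ref{iterate} hold up to a constant. We obtain \eqref{weighted} in $B_1$ with any exponent below $\min(1,\s+\mu)$, on a slightly shorter time interval. After finitely many steps we reach $\mu=\alpha$. One more step bounds $u(t)$ in $C^\theta(B_{7/8})$ for $t\geq-2/3$.

Take $\eta\in C_c^\infty(B_{7/8})$ with $\eta=1$ in $B_{3/4}$. In $B_{2/3}$ the function $\eta u$ solves \eqref{bell} with $f_L=f+L((1-\eta)u)$. This expression only involves $K(y)$ for $|y|\geq1/12$. It is bounded in $C^\alpha$ by \eqref{weighted}, because $d^{-\alpha}\in L^1(\omega)$.

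Now center at any point of $B_{3/5}\times[-1/2,0]$, rescale by a small fixed factor and multiply by a constant. After extending constantly in time for $t<-1$, we obtain a normalized solution. Then \eqref{decay} and Campanato's characterization of the H\"older spaces bound $u(t)$ in $C^{\s+\alpha}$ on a neighborhood of $\overline B_{1/2}$.

It follows that $g:=\cM^-_\cL u+f$ is defined classically, and is bounded and continuous in $B_{1/2}\times(-1/2,0]$. There $u_t=g$ in the viscosity sense, hence classically.
\end{proof}

\section{Blow-up limits}\label{blow}

Throughout this section we fix $N\in\{0,1,2\}$, with $N=2$ only if $\s>1$, and exponents such that
\begin{align}\label{exponents}
0<\alpha_0<\theta<\min(1,\s+\alpha_0),\qquad \s+\alpha_0<\bar\gamma<\s+\theta,\qquad N<\bar\gamma<N+1.
\end{align}

\begin{definition}\label{seq}
Let $u_k$ be normalized solutions with exponents $\alpha_k\geq\alpha_0$ and $\theta$. Let $r_k\to0$ and $\e_k>0$, and write
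\[
\tilde u_k:=\e_k^{-1}u_k^{r_k}=v_k+q_k(x)+\ell_k(x)+c_k(t),\qquad v_k(0,t)=0,
\]
with $\ell_k$ linear and $q_k$ a quadratic form, which vanishes unless $N=2$. We call $(v_k,q_k)$ a \emph{blow-up sequence} if
\begin{align}\label{bu}
\e_k^{-1}r_k^{\s+\alpha_k}\to0,\qquad r_k^{\s-1}|q_k|\to0,\qquad [v_k]_R\le CR^{\bar\gamma}\ \text{ for all }R\geq1.
\end{align}
\end{definition}

For each fixed $R>0$, the pair $(v_k^R,R^2q_k)$ is again a blow-up sequence.

\begin{lemma}\label{select}
Let $\alpha_k\geq\alpha_0$ and $\gamma_k:=\s+\alpha_k$, with $\gamma_k>N$ and $\sup\gamma_k<\bar\gamma$. Let $u_k$ be normalized solutions such that $\sup_rr^{-\gamma_k}E_{u_k}(r)>k$. Then they generate a blow-up sequence for which
\begin{align}\label{selected}
E_{v_k}(1)=1,\qquad E_{v_k}(R)\le2R^{\gamma_k},\qquad[v_k]_R\le CR^{\gamma_k}(1+\log R)\qquad(R\geq1).
\end{align}
\end{lemma}

\begin{proof}
Given a function $w$, let $p_r$ attain $E_w(r)$. Then $[p_{2r}-p_r]_r\le2E_w(2r)$. Summing over dyadic scales $\rho=2^ir$, we get for $R\geq r$
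\begin{align}\label{dyadic}
[w-p_r]_R\le C\sum_{r\le\rho\le2R}\Big(\frac R\rho\Big)^NE_w(\rho),\qquad
|D^2p_R-D^2p_r|\le C\sum_{r\le\rho\le2R}\frac{E_w(\rho)}{\rho^2}.
\end{align}

Take a radius at which $r^{-\gamma_k}E_{u_k}(r)>k$. Let $r_k$ maximize this quotient, up to a factor two, among that radius and the larger ones. Since $E_{u_k}(r)\le r^\theta$ and $\theta<\s+\alpha_0$, we have $r_k\to0$. Let $\e_k:=E_{u_k}(r_k)\geq kr_k^{\gamma_k}/2$, and define $q_k+\ell_k$ by rescaling $p_{r_k}$.

Then \eqref{selected} follows from \eqref{dyadic}. If $N=2$, the second inequality in \eqref{dyadic}, with $R=1$, gives $|q_k|\le Cr_k^{2-\gamma_k}|\log r_k|$. As $\bar\gamma<1+\s$, all of \eqref{bu} holds.
\end{proof}

\begin{lemma}\label{compact}
Every blow-up sequence has a subsequence which converges, locally uniformly and in each seminorm $[\,\cdot\,]_R$, to a function $v$. For every $h$ we have $|\Delta_hv(z)|\le C_h\langle z\rangle^{\bar\gamma-\theta}$. In $\R^n\times(-\infty,0]$,
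\begin{align}\label{limit}
\Delta_hv\text{ satisfies \eqref{ext} with }F=0,\qquad(\Delta_h^2v)_t-\cM^+\Delta^2_hv\le0.
\end{align}
The same holds for every dilation $v^R$. If the families are contained in $\cL_*$, then $\cM^\pm$ can be replaced by $\cM^\pm_{\cL_*}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{incr} to $\tilde u_k$. The functions $\Delta^2_h\tilde u_k$ and $\Delta_h^2v_k$ differ by a constant. The functions $\Delta_h\tilde u_k$ and $\Delta_hv_k$ differ by an affine function with slope $Dq_k(h)$, whose contribution is controlled by \eqref{affine}. By \eqref{bu}, $v_k$ satisfies \eqref{limit} in expanding cylinders with errors $o(1)(|h|^{\alpha_0}+|h|)$.

For bounded $h$ we have $|\Delta_hv_k|\le C|h|^\theta\langle z\rangle^{\bar\gamma-\theta}$. Since $\bar\gamma-\theta<\s$, the tails are uniformly integrable. Lemma \ref{iterate}, with $\mu=\alpha_0$, bounds $v_k(t)$ locally in $C^{\theta'}$ for some $\theta'>\theta$. Theorem \ref{holder} shows that $v_k(x,t)=\Delta_xv_k(0,t)$ is equicontinuous in time. We conclude by Arzel\`a--Ascoli, interpolation and stability.
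\end{proof}

We call $v$ a \emph{blow-up limit}. The next lemma holds for every family $\cL\subset\cL_0$. Fix $\mu\in(\bar\gamma-\theta,\s)$, and let
\[
S(R):=R^{-2}\inf_{\ell\text{ linear in }x}\|v-\ell\|_{L^\infty(Q_R)}.
\]

\begin{lemma}[Concavity]\label{concave}
Let $v$ be a blow-up limit. For $|h|\le\rho$,
\[
\Delta^2_hv\le C|h|^2\sup_{R\geq\rho}(\rho/R)^\mu S(R)\quad\text{in }Q_\rho.
\]
In particular, if $\bar\gamma<2$ then $v(\cdot,t)$ is concave for every $t$.
\end{lemma}

\begin{proof}
By dilation we may take $\rho=1$. Let $W:=\Delta_h^2v$ and $\phi:=\langle z\rangle^\mu$, and assume that $m:=\sup W/\phi>0$. Since $W/\phi\to0$ at infinity, the supremum is attained at some $z_0$. Let $R:=\langle z_0\rangle$.

In a fixed neighborhood of the rescaled point $z_0$ we have $|\phi^R_t|+|\cM^\pm\phi^R|\le CR^\mu$. So $m\phi^R-W^R$ is a non-negative super solution there, with right hand side $-CmR^\mu$, and it vanishes at that point. Rescaling further by a small factor $\tau$ and using Lemma \ref{harnack}, we get
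\[
\frac1{|Q_{\tau R}|}\int_{Q_{\tau R}(z_0)}(m\phi-W)\le C\tau^\s mR^\mu.
\]
Let $\zeta$ be a fixed smooth probability density on $Q_1$, rescaled to $Q_{\tau R}(z_0)$. We have $\phi\geq cR^\mu$ on its support. Fixing $\tau$ small, we deduce that
\[
\frac c2\,mR^\mu\le\int W\zeta=\int(v-\ell)\,\Delta_h^2\zeta
\]
for every linear $\ell$. Thus $mR^\mu\le C|h|^2S(CR)$, which is the estimate.

If $\bar\gamma<2$, then $S(R)\le CR^{\bar\gamma-2}\to0$, and we let $\rho\to\infty$.
\end{proof}

We now use the freedom in the small jumps. Given a quadratic form $q$, the kernel which minimizes its increments is
\[
K_q:=\lambda\chi_{\{q>0\}}+\Lambda\chi_{\{q\le0\}}.
\]
It is even and homogeneous of degree zero, and $K_0\equiv\Lambda$.

\begin{proposition}[Linearization]\label{linear}
Suppose that the families have free small jumps and that $v$ is the limit of $(v_k,q_k)$. Assume one of the following:
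\begin{enumerate}
\item[(a)] $q_k=0$, and $v(\cdot,t)$ is concave for every $t$. In this case let $q:=0$.
\item[(b)] $|q_k|\to\infty$ and $q_k/|q_k|\to q$.
\end{enumerate}
Then every $w=\Delta_hv$ satisfies, in the viscosity sense in $\R^n\times(-\infty,0]$,
\[
w_t=L_{K_q,0}w\quad\text{if }\s\neq1,\qquad\quad|w_t-L_{\Lambda,0}w|\le\beta|Dw|\quad\text{if }\s=1.
\]
\end{proposition}

\begin{proof}
It is enough to prove that
\begin{align}\label{unit}
w_t-L_{K_q,0}w\le\beta|Dw|+\Lambda\int_{B_1^c}|w(x+y,t)-w(x,t)|\,d\nu(y).
\end{align}
Indeed, applying this to $v^R$ replaces $\beta$ by $\beta R^{1-\s}$ and $B_1^c$ by $B_R^c$. We then let $R\to\infty$, recalling that $\beta=0$ if $\s<1$. The opposite inequality follows by changing $h$ to $-h$.

\textbf{Step 1:} Doubling. Let $w-\varphi$ have a strict maximum at $(x_0,t_0)$ in $\overline B_{2\rho_0}(x_0)\times[t_0-\rho_0,t_0]$, with $\rho_0<1$. Let $(x,x',t)$ maximize
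\[
v_k(x+h,t)-v_k(x',t)-\varphi(x,t)-|x-x'|^2/\e
\]
over pairs of points of that cylinder. For $\e$ small and $k$ large, it is close to $(x_0,x_0,t_0)$. Set $\xi:=2(x-x')/\e$. For small $\rho$ and $|y|\geq\rho$, let
\begin{align*}
a_k(y)&:=v_k(x+h+y,t)-v_k(x+h,t)-(\xi+D\varphi(x,t))\cdot y\chi_{B_1}(y),\\
a'_k(y)&:=v_k(x'+y,t)-v_k(x',t)-\xi\cdot y\chi_{B_1}(y).
\end{align*}
For $|y|<\rho$, let $a_k$ and $a_k'$ be the corresponding increments of the test functions. They are bounded by $C_\e|y|^2$.

We apply Lemma \ref{doubling} to $\tilde u_k$, including $q_k+\ell_k$ in the test function. The term $c_k(t)$ cancels. Let $L_{K,b}$ be within $1/k$ of the infimum at $x'$. At $x+h$ we use the operator with the same $b$ and with kernel $K':=K_{q_k}\chi_{B_1}+K\chi_{B_1^c}$. It belongs to the rescaled family and has the same $f_L$. We obtain
\begin{align}\label{surgery}
\varphi_t\le\int(a_k-a_k')K'\,d\nu+b\cdot D\varphi+D_k+o(1)
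\end{align}
as $k\to\infty$, where
\[
D_k:=\int_{B_1}(q_k+a_k')(K_{q_k}-K)\,d\nu.
\]
The term $o(1)$ contains the oscillation of $f_L$, and the operator applied to the affine function $q_k(\cdot+x+h)-q_k(\cdot+x')$. Both tend to zero by \eqref{bu} and \eqref{affine}.

\textbf{Step 2:} $\limsup_kD_k\le C_\e\rho^{2-\s}$. In case (a) we have $D_k\le\Lambda\int_{B_1}(a_k')^+d\nu$. Along a subsequence the maximum points converge. At the limit point the concave function $v(\cdot,t)$ is touched from below by a paraboloid with slope $\xi$, so $Dv(x',t)=\xi$. Hence $\lim a_k'\le0$ in $B_1\setminus B_\rho$.

In case (b) we use that $q_k(K_{q_k}-K)=-|q_k||K_{q_k}-K|$ pointwise. This gives
\[
D_k\le\Lambda\int_{B_1}(|a'_k(y)|-|q_k(y)|)^+d\nu(y).
\]
The functions $a_k'$ are uniformly bounded in $B_1$, and $|q_k(y)|\to\infty$ for almost every $y$. So the integral over $B_1\setminus B_\rho$ tends to zero.

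\textbf{Step 3:} Conclusion. By maximality, $a_k-a_k'\le\delta\varphi(x,t;y)$ for $\rho\le|y|\le\rho_0$. Also $|b|\le\beta$, and $K_{q_k}\to K_q$ almost everywhere. In \eqref{surgery} we let $k\to\infty$, then $\rho\to0$, and then $\e\to0$. The result is \eqref{unit}, tested with $\varphi$ in $B_{\rho_0}(x_0)$.
\end{proof}

\begin{lemma}\label{liouville}
In the situation of Proposition \ref{linear}, if $\s\neq1$ then $v$ is a polynomial in $x$ of degree at most $N$, independent of time.
\end{lemma}

\begin{proof}
By Lemma \ref{incr}, the iterated increments of $w=\Delta_hv$ solve the same linear equation. If a solution is $O(\langle z\rangle^s)$ with $0\le s<\s$, Theorem \ref{holder} at large scales shows that its increments are $O(\langle z\rangle^{s-\bar\alpha})$. It also shows that they vanish when $s<\bar\alpha$.

So all increments of $v$ of some fixed order vanish, and $v(\cdot,t)$ is a polynomial. Its degree is at most $N$ by \eqref{bu}. Then $w(\cdot,t)$ is affine, and constant if $\s<1$. As $K_q$ is even, $w_t=L_{K_q,0}w=0$. Finally, $v(x,t)=\Delta_xv(0,t)$.
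\end{proof}

\section{Estimate below the second order}\label{below}

For $\s=1$ the drift survives in the limit. We need the following identity on the real line, for $0<\mu<1$:
\begin{align}\label{cot}
(-\partial_{ss})^{1/2}\big(\sgn(s)|s|^\mu\big)=\cot(\pi\mu/2)\,\partial_s|s|^\mu.
\end{align}
It follows from the harmonic extension $r^\mu\sin(\mu(\frac\pi2-\vartheta))/\sin(\frac{\mu\pi}2)$, written in polar coordinates. Note that $\mu<\gamma_*-1$ if and only if $a_n\Lambda\cot(\pi\mu/2)>\beta$. The next proof uses the reflection argument of A. Kiselev, F. Nazarov and A. Volberg \cite{KNV}.

\begin{lemma}\label{critical}
Let $\s=1$ and $|w_t-L_{\Lambda,0}w|\le\beta|Dw|$ in $\R^n\times(-\infty,0]$. If $|w|\le C\langle z\rangle^s$ with $0\le s<\gamma_*-1$, then $w$ is constant.
\end{lemma}

\begin{proof}
Fix $\mu\in(s,\gamma_*-1)$ and let $\phi:=(1+|x|^2+|x'|^2+t^2)^{\mu/2}$. We claim that, for a small $\eta>0$ and every $\e>0$,
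\begin{align}\label{modulus}
w(x,t)-w(x',t)\le\e\big(|x-x'|^\mu+\eta\phi\big).
\end{align}
Letting $\e\to0$ then shows that $w$ does not depend on $x$, and the equation gives $w_t=0$.

If \eqref{modulus} fails, the difference of its two sides has a positive maximum at some $(x,x',t)$, with $d:=|x-x'|>0$. Let $R:=\phi(x,x',t)^{1/\mu}\geq d/2$. The first derivatives of $\phi$ are bounded there by $CR^{\mu-1}\le Cd^{\mu-1}$. Lemma \ref{doubling}, with $\rho\to0$, gives
\begin{align}\label{two}
0\le L_{\Lambda,0}w(x,t)-L_{\Lambda,0}w(x',t)+\e(2\beta\mu+C\eta)d^{\mu-1},
\end{align}
where the operators are principal values.

Let $k(y):=\Lambda|y|^{-n-1}$. Let $H$ be the half space of the points closer to $x$ than to $x'$, and let $\bar y$ be the reflection of $y$ across $\partial H$. Define a positive measure $\Pi$ on pairs $(y,y')$ as the sum of two parts. The first has density $k(y-x)-k(y-x')$ on the pairs $(y,\bar y)$ with $y\in H$. The second has density $\min(k(y-x),k(y-x'))$ on the pairs $(y,y)$. The marginals of $\Pi$ are $k(\cdot-x)$ and $k(\cdot-x')$. Therefore the difference of the operators in \eqref{two} equals
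\[
\text{p.v.}\int\big[w(y,t)-w(y',t)-w(x,t)+w(x',t)\big]\,d\Pi.
\]
By maximality, this is at most
\[
\e\,\text{p.v.}\int(|y-y'|^\mu-d^\mu)\,d\Pi+\e\eta\,\text{p.v.}\int\big(\phi(y,y',t)-\phi(x,x',t)\big)\,d\Pi.
\]

In the second integral we may subtract the linear terms in $y-x$ and $y'-x'$, each truncated at length $R$, since the marginals are symmetric. What remains is bounded by $CR^\mu(\psi(|y-x|/R)+\psi(|y'-x'|/R))$, where $\psi(r):=\min(r^2,r^\mu)$. So that integral is at most $CR^{\mu-1}$.

For the first integral, let $\varsigma$ be the signed distance to $\partial H$, positive in $H$, and let $g:=\frac12\sgn(\varsigma)|2\varsigma|^\mu$. On the support of $\Pi$ we have $|y-y'|^\mu=g(y)-g(y')$. By \eqref{cot}, the integral equals
\[
L_{\Lambda,0}g(x)-L_{\Lambda,0}g(x')=-2a_n\Lambda\mu\cot(\pi\mu/2)\,d^{\mu-1}.
\]
Thus \eqref{two} yields $0\le2\mu(\beta-a_n\Lambda\cot(\pi\mu/2))+C\eta$, which is false for small $\eta$.
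\end{proof}

\begin{proof}[Proof of \eqref{est} in Theorem \ref{main} for $\s+\alpha<2$]
Choose the exponents in \eqref{exponents} with $\alpha_0=\alpha$ and $N=\lfloor\s+\alpha\rfloor\le1$. If $\s=1$, take $\bar\gamma<\gamma_*$ and $\theta$ so close to one that $\bar\gamma-\theta<\gamma_*-1$.

If \eqref{decay} fails, Lemmas \ref{select} and \ref{compact} give a blow-up limit $v$ with $E_v(1)=1$. It is concave in $x$ by Lemma \ref{concave}, so Proposition \ref{linear}(a) applies. If $\s\neq1$, Lemma \ref{liouville} gives $E_v(1)=0$. If $\s=1$, every $\Delta_hv$ is constant by Lemma \ref{critical}. Then $v$ is linear and independent of time, and again $E_v(1)=0$. This contradiction proves \eqref{decay}, and Proposition \ref{reduction} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $\mu:=\gamma_*-1\in(0,1)$ and $u(x):=-\min(|x_1|,3)^{\gamma_*}$. For $x,y\in B_1$ we have $\delta u(x;y)\le0$. Condition \eqref{drift} implies $|b|\le\beta$, and it does not restrict $K$ outside $B_1$. Hence, in $B_1$,
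\[
\cM^-u=L_{\Lambda,0}u-\beta\gamma_*|x_1|^\mu-(\Lambda-\lambda)\int_{B_1^c}(u(x+y)-u(x))^+d\nu(y).
\]
The last term is Lipschitz. Applying \eqref{cot} to $\partial_1u$, we see that $L_{\Lambda,0}u$ differs by a smooth function from
\[
a_n\Lambda\gamma_*\cot(\pi\mu/2)|x_1|^\mu=\beta\gamma_*|x_1|^\mu.
\]
So $f:=-\cM^-u$ is Lipschitz in $B_1$, while $u$ is not better than $C^{\gamma_*}$ at the origin.
\end{proof}

\section{Further regularity}\label{further}

In this section $\s>1$ and $N=2$. A blow-up limit can now grow quadratically, so Lemma \ref{concave} no longer gives concavity by itself. We will see that the limit is semiconcave and asymptotic at infinity to a quadratic form. Proposition \ref{linear}(b) forces this form to vanish, and then the limit is concave after all.

\begin{proof}[Proof of \eqref{est} in Theorem \ref{main} for $\s+\alpha>2$]
Fix the exponents in \eqref{exponents} with $\alpha_0=2-\s$. Suppose that no $\kappa$ works. By Proposition \ref{reduction}, \eqref{decay} fails for a sequence of exponents $\gamma_k=\s+\alpha_k\searrow2$. Lemmas \ref{select} and \ref{compact} give a blow-up sequence $(v_k,q_k)$ whose limit satisfies
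\begin{align}\label{quadratic}
E_v(1)=1,\qquad E_v(R)\le2R^2\quad\text{for }R\geq1.
\end{align}
By Proposition \ref{linear}(b) and Lemma \ref{liouville}, the forms $q_k$ are bounded. Adding them to $v_k$ and passing to a subsequence, we may assume that $q_k=0$. This does not affect \eqref{selected} or \eqref{quadratic}.

\textbf{Step 1:} Rescalings of $v$. By the last bound in \eqref{selected},
\[
\sup_{R\geq1}R^{-\bar\gamma}[v_k-v]_R\to0.
\]
Let $R_j\geq1$ and $c_j>0$, and let $\pi_j$ be polynomials of degree at most two, with $\pi_j(0)=0$ and quadratic part $\pi_j^{(2)}$. Suppose that
\begin{align}\label{Vj}
V_j:=c_j(v-\pi_j)^{R_j}\quad\text{satisfy}\quad[V_j]_R\le CR^{\bar\gamma}\ \text{ for }R\geq1.
\end{align}
Replace $v$ by $v_{k(j)}$, with $k(j)$ large enough. We obtain a blow-up sequence, with quadratic forms $c_jR_j^2\pi_j^{(2)}$, whose distance to $V_j$ tends to zero in every seminorm $[\,\cdot\,]_R$. So the results of Section \ref{blow} apply to the sequence $V_j$.

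\textbf{Step 2:} The Hessian is controlled by the excess along a sequence of scales. Let $p_R$ attain $E_v(R)$, with $p_R(0)=0$. The quotient $R^{-\bar\gamma}E_v(R)$ is positive for $R\geq1$ and tends to zero. Hence there are $R_j\to\infty$ such that
\[
E_v(R)\le2(R/R_j)^{\bar\gamma}E_v(R_j)\quad\text{for all }R\geq R_j.
\]
We claim that
\begin{align}\label{hessian}
|D^2p_{R_j}|\le CR_j^{-2}E_v(R_j).
\end{align}
Take $\pi_j=p_{R_j}$ and $c_j=1/E_v(R_j)$. Then $E_{V_j}(1)=1$, and \eqref{Vj} holds by \eqref{dyadic} because $\bar\gamma>2$. If \eqref{hessian} failed, the quadratic forms would be unbounded. Proposition \ref{linear}(b) and Lemma \ref{liouville} would then give a limit with zero excess, a contradiction.

\textbf{Step 3:} $v$ is semiconcave. By \eqref{quadratic} and \eqref{hessian}, the matrices $D^2p_{R_j}$ are bounded. Let $l_j$ be the linear part of $p_{R_j}$. By \eqref{dyadic},
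\begin{align}\label{loggrowth}
[v-l_j]_R\le CR^2\big(1+\log(R/R_j)\big)\quad\text{for }R\geq R_j.
\end{align}
Lemma \ref{concave}, with $\rho=R_j\to\infty$, shows that
\[
m(h):=\sup_{\R^n\times(-\infty,0]}\Delta_h^2v\le C|h|^2.
\]

The function $m(h)-\Delta^2_hv$ is a non-negative super solution with infimum zero. Given $\e>0$, choose $z_0$ where it is smaller than $\e$. By Lemma \ref{harnack}, its average over every cylinder $Q_R(z_0)$ is at most $C\e$. Given a compact subset of $\R^n\times(-\infty,0)$, there is $T$, independent of $z_0$, such that the dilation of the set by $R_j$ lies in $Q_{TR_j}(z_0)$ for large $j$. It follows that
\begin{align}\label{L1}
(\Delta_h^2v)^{R_j}\to m(h)\quad\text{in }L^1_{\rm loc}(\R^n\times(-\infty,0)).
\end{align}

\textbf{Step 4:} $v$ is concave. Let now $V_j:=R_j^{-2}(v-l_j)^{R_j}$. By \eqref{loggrowth} and Step 1, a subsequence converges to a blow-up limit $V$. In the sense of distributions,
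\[
(\Delta_h^2v)^{R_j}=R_j^2\,\Delta^2_{h/R_j}V_j\to D^2V\,h\cdot h.
\]
By \eqref{L1}, $V(x,t)=q(x)+a(t)\cdot x$, where $q$ is a quadratic form with $2q(h)=m(h)$. The inequalities \eqref{limit} for the first increments of $V^R$ give $|a'|\le CR^{1-\s}|q|$. Letting $R\to\infty$, we see that $a$ is constant.

Hence $V$ is a polynomial independent of time, and
\[
R_j^{-2}E_v(R_j)=E_{V_j}(1)\to0.
\]
By \eqref{hessian} we also have $D^2p_{R_j}\to0$. Together these give $[V_j]_1\to0$, so $q=0$. This means that $m(h)=0$ for every $h$, that is, $v$ is concave in $x$.

Now Proposition \ref{linear}(a) and Lemma \ref{liouville} give $E_v(1)=0$, which contradicts \eqref{quadratic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
We already know that \eqref{decay} holds with some exponent $\gamma'>2$. In particular $D^2u$ is continuous. Consider the normalized solutions given by Proposition \ref{reduction}, centered in a compact set where $D^2u\neq0$. It suffices to prove \eqref{decay} for them with the given $\alpha$.

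If it fails, apply Lemma \ref{select} with $\alpha_0=\alpha$. Then $\e_k\le Cr_k^{\gamma'}$. By \eqref{dyadic}, the Hessian of the optimal polynomial at the scale $r_k$ is within $Cr_k^{\gamma'-2}$ of the Hessian at the center. Thus $|q_k|\geq cr_k^2/\e_k\to\infty$. Proposition \ref{linear}(b) and Lemma \ref{liouville} contradict $E_v(1)=1$.
\end{proof}

\section{Stable kernels}\label{secstable}

For a general family in $\cL_*$ the limit equation remains nonlinear. We extract from it a property of convex functions which does not involve the ellipticity constants and is invariant under linear maps.

\begin{proof}[Proof of Theorem \ref{stable}]
Let $s:=\max(1,\s)$, and let $\kappa_*<\min(\s,2-\s)$ be chosen below. Fix the exponents in \eqref{exponents} with $\alpha_0=\alpha$, $N=\lfloor\s+\alpha\rfloor$ and $\bar\gamma<s+\kappa_*$. If \eqref{decay} fails for stationary solutions, we get a stationary blow-up limit $v$ with $E_v(1)=1$. It is concave by Lemma \ref{concave}. If $N=0$, it grows sublinearly and is constant, a contradiction. So $N=1$, $\bar\gamma>s$, and $v$ is not affine.

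Subtracting from $-v$ a supporting plane, we obtain a convex function $U\geq0$, not identically zero, with $U(0)=0$ and $U\le C(1+|x|^{\bar\gamma})$. Let $V(y):=U(y)+U(-y)$.

\textbf{Step 1:} An invariant property. Call $x$ a \emph{good point} if $U$ is touched from above at $x$, locally, by a paraboloid. For a good point define
\[
g_x(e):=\int_0^\infty\big(\Delta_{re}^2U(x)-V(re)\big)\frac{dr}{r^{1+\s}}\in[-\infty,\infty).
\]
Since $U\geq0=U(0)$, the function $\Delta_xU$ is touched from above at the origin by a paraboloid. Lemma \ref{compact} gives $\cM^+_{\cL_*}\Delta_xU\geq0$. Testing in shrinking balls, we find
\[
\int_{S^{n-1}}(\Lambda g_x^+-\lambda g_x^-)\geq0.
\]
The function $g_x$ is bounded above on the sphere. So $g_x>-\infty$ almost everywhere, and $g_x\geq0$ on a set of positive measure.

The set $\{V=0\}$ is convex and symmetric, and $U$ is invariant along the lines that it contains. Passing to the quotient by the subspace that they form, we may assume that $U$ is defined in $\R^m$, with $1\le m\le n$, and that $V$ is coercive. We retain the following:
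\begin{align}\label{star}
\text{for every good point $x$ there is $e\neq0$ with }g_x(e)\geq0.
\end{align}
This property is preserved by linear changes of variables and by positive multiples.

\textbf{Step 2:} Normalization. Let $\|\cdot\|_t$ be the norm with unit ball $\{V\le t\}$. If $\s\geq1$, set
\[
\Phi_t(e):=\int_0^\infty\min(V(re),t)\frac{dr}{r^{1+\s}}=\frac1\s\int_0^t\|e\|_\tau^\s\,d\tau,\qquad A_t:=\{\Phi_t\le1\}.
\]
By Step 1, $\Phi_t$ is finite almost everywhere. Being convex, it is finite everywhere, and $\Phi_t^{1/\s}$ is a norm. If $\s<1$, set $A_t:=t^{-1}\{V\le t\}$.

In both cases the sets $A_t$ are symmetric convex bodies which decrease continuously with $t$. For $t\geq1$, the growth of $V$ implies that $A_t$ contains a ball of radius $ct^{1/\bar\gamma-1/s}$. Let $\e:=n\kappa_*$. Then $t^\e|A_t|\to\infty$, so this function attains its minimum over $[1,\infty)$.

After multiplying $U$ by a constant, the minimum is attained at $t=1$. By John's lemma, after a linear change of variables, $B_1\subset A_1\subset\overline B_{\sqrt n}$. We claim that, for $t\geq1$,
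\begin{align}\label{inclusion}
A_t\supset\varrho_tA_1,\qquad\varrho_t:=1-(1-t^{-\e})^{1/n}\geq t^{-\e}/n.
\end{align}
Otherwise there is a linear function $\ell$ with $\max_{A_1}\ell=1$ and $\max_{A_t}\ell<\varrho_t$. Each cap $A_1\cap\{\pm\ell\geq\varrho_t\}$ contains a copy of one half of $A_1$, scaled by $1-\varrho_t$. Then $|A_t|<(1-(1-\varrho_t)^n)|A_1|=t^{-\e}|A_1|$, against the minimality.

We also note the following. If $U\le M$ in $\overline B_2$, the maximum of $U-2M|x|^2$ over $\overline B_2$ is attained at a good point $x\in B_1$, where
\begin{align}\label{good}
\Delta^2_yU(x)\le4M|y|^2\quad\text{for }|y|\le1.
\end{align}

\textbf{Step 3:} The case $\s\geq1$. The number $\eta:=\sup_{t\geq1}t^{-1/4}(\varrho_t^{-\s}-1)$ tends to zero with $\e$. For $|e|=1$ we have $1/n\le\Phi_1(e)\le1$. By \eqref{inclusion},
\[
\frac{t-1}\s\|e\|_t^\s\le\Phi_t(e)-\Phi_1(e)\le\eta\,t^{1/4}.
\]
So $\|e\|_t^\s\le4\eta t^{-3/4}$ for $t\geq2$. Replace $U$ by $U(R\,\cdot)$, with $R^\s=1/(4\eta)$. The new function satisfies
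\[
U(y)\le V(y)\le2+|y|^{4\s/3},\qquad\int_0^1V(re)\frac{dr}{r^{1+\s}}\geq\frac1{4n\eta}-1.
\]
Let $x$ be as in \eqref{good}. By convexity, $|\Delta^2_yU(x)-V(y)|\le C|y|^{4\s/3-1}$ for $|y|\geq1$, and $4\s/3-1<\s$. Hence
\[
g_x(e)\le C-\frac1{4n\eta}\quad\text{for every unit vector }e,
\]
with $C$ depending only on $\s$. This contradicts \eqref{star} if $\kappa_*$ is small in terms of $n$ and $\s$.

\textbf{Step 4:} The case $\s<1$. Now \eqref{inclusion} and $A_t\subset A_1$ give, for $\e\le1/2$,
\[
|y|/\sqrt n-1\le V(y)\le C(1+|y|)^{1/(1-\e)},
\]
with $C$ depending only on $n$. Suppose that there are such functions $U_j$, all satisfying \eqref{star}, with $\e_j\to0$. We may assume that $m$ is fixed. Replace $U_j$ by $U_j(R_j\cdot)/R_j$, where $R_j\to\infty$ and $R_j^{\e_j}\to1$.

A subsequence converges locally uniformly to a convex function $U_\infty\le C(1+|x|)$, with $V_\infty(y)\geq|y|/\sqrt n$. As $R\to\infty$, the functions $U_\infty(R\,\cdot)/R$ converge to a convex function $P$, homogeneous of degree one, with $P(y)+P(-y)\geq|y|/\sqrt n$. After a further, sufficiently slow, dilation we may therefore assume that $U_j\to P$ and $U_j\le C(1+|x|)^{1+\s/2}$.

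Let $x_j\to x$ be the good points given by \eqref{good}. The functions $G_j(y):=\Delta_y^2U_j(x_j)-V_j(y)$ satisfy $G_j\le C\min(|y|^2,|y|^{\s/2})$. They converge locally uniformly to
\[
G(y):=\Delta^2_yP(x)-P(y)-P(-y).
\]
Since $P$ is subadditive, $G\le0$. Moreover, $G(y)\le C|y|^2-|y|/\sqrt n$ in $B_1$. It follows that $g_{x_j}<0$ on the whole unit sphere for large $j$, which contradicts \eqref{star}.

Thus \eqref{decay} holds for a suitable $\kappa_*=\kappa_*(n,\s)$, and Proposition \ref{reduction} concludes the proof.
\end{proof}

\end{document}
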